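\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\sg}{\sigma}
\newcommand{\ka}{\kappa}
\newcommand{\Om}{\Omega}
\newcommand{\cR}{\mathcal R}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\osc}{osc}

\title[Stable solutions to $k$-Hessian equations]{Stable solutions to $k$-Hessian equations:\\ the optimal dimension for all large $k$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study stable solutions to $S_k(D^2w)=F(-w)$ in dimension $d$, with no symmetry assumption and with an arbitrary $C^1$ nonlinearity. For all $k$ larger than an absolute constant, we prove an interior H\"older estimate, independent of $F$, in the optimal range $d\le 2k+7$. For every $k\ge2$, we prove it for $d\le 2k+2$. In the same ranges, the extremal solution of the Gelfand-type problem in a uniformly convex domain is smooth for every smooth positive nondecreasing $F$ growing faster than $s^k$. This answers the $k$-Hessian version of a question of Brezis, in such domains, for all but finitely many $k$. The proof rests on a chain of integral identities linking Newton tensors of consecutive orders.
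\end{abstract}

\maketitle

{\footnotesize
\noindent\textbf{Keywords:} $k$-Hessian equation; stable solution; extremal solution; critical dimension; Newton tensors; Liouville--Bratu--Gelfand problem

\noindent\textbf{2020 MSC:} 35J60, 35B35, 35B45, 35B65}

\section{Introduction}

Let $\Om\subset\R^d$ be a bounded domain and $2\le k\le d$. The subject of this paper is the problem
\begin{equation}\label{P}\tag{$P_\la$}
\begin{cases}
S_k(D^2w)=\la F(-w)&\text{in }\Om,\\
w=0&\text{on }\partial\Om,
\end{cases}
\end{equation}
where $S_k(D^2w)$ is the $k$-th elementary symmetric function of the eigenvalues of $D^2w$, and $\la>0$. If $F$ is positive and grows fast enough, solutions exist up to a critical parameter $\la^\#$. We ask in which dimensions the solution at $\la^\#$ is regular, whatever $F$ is. The radial theory suggests the answer $d\le 2k+7$. We confirm it, without symmetry, for all sufficiently large $k$.

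\subsection{Extremal solutions and the critical dimension}
For $k=1$ the question has a long history. If $F(s)=e^s$, the extremal solution is singular in a ball when $d\ge10$ \cite{JL}, and it is regular in every smooth domain when $d\le9$ \cite{CR}. Brezis asked whether the latter holds for all convex superlinear nonlinearities \cite{Br,BV}. This was proved for $d\le3$ by Nedev \cite{Ne}, for $d\le4$ in convex domains by Cabr\'e \cite{C10}, and in balls by Cabr\'e and Capella \cite{CC}. The full answer is due to Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS}, who proved a universal H\"older estimate for stable solutions when $d\le9$. Their interior estimate was later extended to the $p$-Laplacian \cite{CMS} and to nonlinearities that change sign \cite{PZZ,HZZ}.

For $k\ge2$, the known results concern radial solutions. Jacobsen and Schmitt \cite{JS} found the threshold $d=2k+8$ for the exponential, and Wang and Lei \cite{WL} studied stability for powers. Do \'O, Shamarova and da Silva \cite{OSS} constructed singular solutions for fast-growing $F$. They also showed that in a ball \eqref{P} has a solution at $\la^\#$, which is either regular or singular \cite[Theorem 1.4]{OSS}. The closest results to ours are those of Navarro and S\'anchez \cite{NS1,NS2}, who proved that \emph{radial} stable solutions are bounded when $d<2k+8$, for general nonlinearities. We know of no earlier bound for nonradial stable solutions with a general $F$, for any $k\ge2$ and $d>2k$.

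\subsection{Our setting: admissibility and stability}
Let $\sg_j$ be the elementary symmetric functions and $\Gamma_k=\{\sg_1>0,\dots,\sg_k>0\}$. A $C^2$ function is \emph{admissible} if the eigenvalues of its Hessian lie in $\overline\Gamma_k$ at every point. Let $F\in C^1(\R)$. As in \cite{NS2}, an admissible solution to
\begin{equation}\label{eq}
S_k(D^2w)=F(-w)\quad\text{in }\Om
\end{equation}
is called \emph{stable} if
\begin{equation}\label{stab}
\int_\Om F'(-w)\,\varphi^2\le\int_\Om S_k^{ij}(D^2w)\,\varphi_i\varphi_j\qquad\text{for all }\varphi\in C^1_c(\Om),
\end{equation}
where $S_k^{ij}=\partial S_k/\partial w_{ij}$. This says that the linearized operator is nonnegative.

\subsection{Contributions and comparison with earlier results}
Our main result is the following estimate.

\begin{thm}\label{main}
There is an absolute constant $k_0$ with the following property. Let $2\le k\le d$, and suppose that
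\begin{equation}\label{D}\tag{D}
k\ge k_0\ \text{ and }\ d\le 2k+7,\qquad\text{or}\qquad d\le 2k+2 .
\end{equation}
Let $F\in C^1(\R)$, and let $w\in C^3(B_1)$ be an admissible stable solution to \eqref{eq} in $B_1\subset\R^d$. Then
\[
\|w\|_{C^\alpha(\overline B_{1/2})}\le C\,\|w\|_{L^1(B_1)},
\]
where $\alpha>0$ and $C$ depend only on $k$. For $k\ge k_0$ one can take $\alpha=\frac1{2k+2}$.
\end{thm}

No monotonicity, convexity or growth of $F$ is assumed, and the equation may be degenerate. The bound $d\le2k+7$ cannot be improved for any $k$ (Remark \ref{sharp}). Thus, for $k\ge k_0$, Theorem \ref{main} is the exact counterpart of the interior estimate of \cite{CFRS}. The range $d\le2k+2$, which is valid for every $k\ge2$, is the counterpart of the range $d\le4$ in \cite{C10}.

We stress one limitation. The constant $k_0$ can be computed from the proof, but it is very large and we have not tried to reduce it. The finitely many cases $2\le k<k_0$, $2k+3\le d\le2k+7$ are not settled here.

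Let $\la^\#$ be the supremum of those $\la$ for which \eqref{P} has an admissible solution in $C^\infty(\overline\Om)$. Admissible solutions are negative, and we call a solution \emph{minimal} if its absolute value is pointwise the smallest.

\begin{thm}\label{extremal}
Assume \eqref{D}. Let $\Om$ be smooth, bounded and uniformly convex. Let $F\in C^\infty[0,\infty)$ be positive and nondecreasing, with $F(s)/s^k\to\infty$ as $s\to\infty$. Then $0<\la^\#<\infty$, and for each $\la\in(0,\la^\#]$, including $\la=\la^\#$, problem \eqref{P} has a minimal solution $w_\la\in C^\infty(\overline\Om)$. This solution is stable, and $w_\la\to w_{\la^\#}$ in $C^2(\overline\Om)$ as $\la\uparrow\la^\#$.
\end{thm}

Hence, under \eqref{D}, the extremal solution is regular, not only in balls but in all uniformly convex domains. We also obtain a Liouville theorem; see \cite{DF} for $k=1$.

\begin{cor}\label{liouville}
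Assume \eqref{D} and let $F\in C^1(\R)$. Every admissible stable solution $w\in C^3(\R^d)$ to \eqref{eq} that is bounded from above is constant.
\end{cor}

\subsection{Methods}
The proof in \cite{CFRS} tests stability with $x\cdot\nabla w$ times a power of $|x|$, and a Pohozaev identity then gives an integrand with a sign. For $k\ge2$ the corresponding integrand contains $D^2w$ and has no sign. Moreover, there is no a priori control on the ellipticity of $S_k^{ij}$. We therefore proceed differently.

We use stability only once, with the test function $|\nabla w|\,|x|^{1-b/2}$. The factor $|\nabla w|$ goes back to Sternberg and Zumbrun \cite{SZ}, and power weights were combined with it in \cite{CC,C19}. For the Laplacian, this test function is not known to give the optimal dimension outside the radial case. What makes it work for large $k$ is that admissibility provides many nonnegative divergence-free tensors, the Newton tensors $T_0,\dots,T_{k-1}$. Their divergence structure is due to Reilly \cite{Re}, and it underlies the local estimates of Trudinger and Wang \cite{TW}.

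The new ingredient is the way in which these tensors are linked. We evaluate each $T_{k-l}$ on the radial direction and on the direction of $\nabla w$, and integrate with a suitable weight. Three identities show that, up to errors of order $k^{-1/2}$, all the resulting integrals are expressed through a single sequence $m_0,m_1,\dots$. Positivity of the tensors makes this sequence log-convex. A trace inequality at a large fixed index then forces it to be almost nonincreasing. With this information, stability gives a weighted energy bound as soon as
\[
b+1>\Big(\frac b2-1\Big)^2,\qquad\text{that is,}\qquad 0<b<8 .
\]
Such a bound implies H\"older continuity when $d-2k<b$.

\subsection{Structure of the paper}
Section \ref{s2} contains the facts on Newton tensors that do not involve the equation. In Section \ref{s3} we derive the weighted estimates and prove Theorem \ref{main} and Corollary \ref{liouville}. Section \ref{s4} is devoted to Theorem \ref{extremal} and to the optimality of the dimension.

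\section{Newton tensors of admissible functions}\label{s2}

\subsection{Notation and standard facts}
Let $A$ be a symmetric $d\times d$ matrix with eigenvalues $\ka=(\ka_1,\dots,\ka_d)$, and write $\sg_j=\sg_j(\ka)$. By $(\ka|i)$ and $(\ka|im)$ we mean $\ka$ with one or two entries deleted. Using the generalized Kronecker symbol, define
\begin{align*}
T_j(\xi,\eta)&=\tfrac1{j!}\,\delta^{a\,i_1\dots i_j}_{c\,m_1\dots m_j}\,\xi_a\eta_c\,A_{i_1m_1}\cdots A_{i_jm_j},\\
N_j(\xi,\xi';\eta,\eta')&=\tfrac1{j!}\,\delta^{a\,a'\,i_1\dots i_j}_{c\,c'\,m_1\dots m_j}\,\xi_a\xi'_{a'}\eta_c\eta'_{c'}\,A_{i_1m_1}\cdots A_{i_jm_j}.
\end{align*}
We identify $T_j$ with its matrix, so that $T_0=I$ and $T_{k-1}=(S_k^{ij})$. In an orthonormal eigenbasis of $A$, the matrix $T_j$ is diagonal with entries $\sg_j(\ka|i)$, and
\begin{equation}\label{Ndiag}
N_j(\xi,\xi';\eta,\eta')=\sum_{i<m}\sg_j(\ka|im)\,(\xi_i\xi'_m-\xi_m\xi'_i)(\eta_i\eta'_m-\eta_m\eta'_i).
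\end{equation}
Consequently,
\begin{equation}\label{Talg}
\tr T_j=(d-j)\sg_j,\qquad \tr(T_jA)=(j+1)\sg_{j+1},\qquad T_jA=\sg_{j+1}I-T_{j+1}.
\end{equation}
If $(\epsilon_a)$ is an orthonormal basis and $\nu$ is a unit vector, then
\begin{equation}\label{Nalg}
\begin{gathered}
\sum_aN_j(\epsilon_a,\xi;\epsilon_a,\eta)=(d-1-j)T_j(\xi,\eta),\qquad
\sum_aN_j(\epsilon_a,\xi;A\epsilon_a,\eta)=(j+1)T_{j+1}(\xi,\eta),\\
N_j(A\nu,\xi;\nu,\xi)=T_{j+1}(\xi,\xi)-(\xi\cdot\nu)\,T_{j+1}(\xi,\nu)-N_{j+1}(\nu,\xi;\nu,\xi).
\end{gathered}
\end{equation}
These formulas follow from \eqref{Ndiag}; for the last one, use $\ka_i\sg_j(\ka|im)=\sg_{j+1}(\ka|m)-\sg_{j+1}(\ka|im)$.

We recall (see \cite[Section 2]{W}) that $\Gamma_k$ is convex and that $\ka\in\Gamma_k$ implies $(\ka|i)\in\Gamma_{k-1}$. In particular, $T_j\ge0$ on $\overline\Gamma_k$ for $j\le k-1$. We also use Newton's inequality, valid for all $\mu\in\R^n$ and $1\le j\le n-1$:
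\begin{equation}\label{newton}
\sg_{j+1}(\mu)\,\sg_{j-1}(\mu)\le\frac{j\,(n-j)}{(j+1)(n-j+1)}\,\sg_j(\mu)^2 .
\end{equation}

For a function $w\in C^3$ we always take $A=D^2w$, and we set
\[
z=|\nabla w|,\qquad \nu=\nabla w/z,\qquad r=|x|,\qquad e=x/r .
\]
On $\{z=0\}$ we let $\nu$ be a fixed unit vector. Since $A=0$ a.e.\ on this set, $\nabla z=A\nu$ a.e. By the symmetry of $D^3w$, the tensors $T_j$ and $N_j$ are divergence free in their first index \cite{Re}. Together with \eqref{Talg}, this gives, for integers $p\ge0$,
\begin{align}
\dv(z^pT_j\nabla w)&=z^p\big[(j+1+p)\sg_{j+1}-p\,T_{j+1}(\nu,\nu)\big],\label{div1}\\
\dv(z^{p+1}T_jx)&=z^{p+1}\tr T_j+(p+1)\,z^pr\big[(e\cdot\nu)\sg_{j+1}-T_{j+1}(e,\nu)\big].\label{div2}
\end{align}

\subsection{Pointwise inequalities}
The dependence of the constants on $k$ is essential for us. We therefore prove the following lemma, although inequalities of this type are classical (see \cite{LT}).

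\begin{lem}\label{low}
Let $\ka\in\overline\Gamma_k$ and $d\ge k+2$.
\begin{itemize}
\item[(i)] For $1\le l\le k$, we have $0\le T_{k-l}\le\frac{k}{d\,l}\,(\tr T_{k-l})\,I$.
\item[(ii)] For $0\le j\le k-1$ and $i\ne m$, we have $\sg_j(\ka|im)^2\le k\,\sg_j(\ka|i)\,\sg_j(\ka|m)$. In particular, $|N_j(\xi,\xi';\xi,\xi')|\le\sqrt k\,\tr T_j$ for unit vectors $\xi,\xi'$.
\end{itemize}
\end{lem}

\begin{proof}
By continuity we may assume $\ka\in\Gamma_k$. The cases $l=k$ and $j=0$ are trivial.

(i) Let $j=k-l\ge1$ and $\mu=(\ka|i)\in\Gamma_{k-1}$. Since $\sg_k(\ka)=\sg_k(\mu)+\ka_i\sg_{k-1}(\mu)>0$, repeated use of \eqref{newton} gives
\[
-\ka_i<\frac{\sg_k(\mu)}{\sg_{k-1}(\mu)}\le\frac{d-k}{k}\cdot\frac{j}{d-j}\cdot\frac{\sg_j(\mu)}{\sg_{j-1}(\mu)} .
\]
Therefore
\[
\tr T_j=(d-j)\big(\sg_j(\mu)+\ka_i\sg_{j-1}(\mu)\big)\ge\Big(d-j-\frac{(d-k)j}k\Big)\sg_j(\mu)=\frac{d\,l}k\,\sg_j(\ka|i).
\]

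(ii) Let $\mu=(\ka|im)$. Expanding in $\ka_i$ and $\ka_m$, we find
\[
\sg_j(\ka|i)\sg_j(\ka|m)=\sg_{j+1}(\ka)\sg_{j-1}(\mu)+\sg_j(\mu)^2-\sg_{j+1}(\mu)\sg_{j-1}(\mu).
\]
The first term on the right is nonnegative. By \eqref{newton}, the rest is at least $\sg_j(\mu)^2/(j+1)$. The bound for $N_j$ follows from \eqref{Ndiag}.
\end{proof}

The tensor $T_k$ has no sign. The next lemma controls it by the quantity that will come from stability. For a unit vector $\nu$, define
\begin{equation}\label{q}
q=\tr(T_{k-1}A^2)-T_{k-1}(A\nu,A\nu)=\sum_i\sg_{k-1}(\ka|i)\,\ka_i^2\,(1-\nu_i^2).
\end{equation}

\begin{lem}\label{top}
Let $k\ge2$, $2k\le d\le3k$ and $\ka\in\overline\Gamma_k$. Put $\omega=(q\,\tr T_{k-1})^{1/2}$. Then, for unit vectors $\xi,\xi'$,
\[
0\le\sg_k\le\frac{8\omega}k,\qquad -\frac{2\omega}{\sqrt k}\,I\le T_k\le 6\omega\,I,\qquad |N_k(\xi,\xi';\xi,\xi')|\le8\sqrt k\,\omega .
\]
\end{lem}

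\begin{proof}
Assume again $\ka\in\Gamma_k$, and write $a_i=\sg_{k-1}(\ka|i)>0$. Order the eigenvalues so that $\nu_1^2$ is the largest of the $\nu_i^2$. Then $\nu_i^2\le\frac12$ for $i\ge2$, and hence
\begin{equation}\label{qprime}
q':=\sum_{i\ge2}a_i\ka_i^2\le2q .
\end{equation}
Let $\mu=(\ka|1)$ and $h_j=\sum_m\mu_m^2\sg_{j-1}(\mu|m)=\sg_1(\mu)\sg_j(\mu)-(j+1)\sg_{j+1}(\mu)$. Then $q'=h_k+\ka_1h_{k-1}$, and $h_{k-1}\ge0$ because $\mu\in\Gamma_{k-1}$. Since $a_1=\sg_{k-1}(\mu)$ and $\ka_1a_1=\sg_k(\ka)-\sg_k(\mu)$, we get
\[
a_1q'=\sg_k(\ka)\,h_{k-1}+k\,\sg_k(\mu)^2-(k+1)\sg_{k+1}(\mu)\sg_{k-1}(\mu)\ge\frac k{d-k}\,\sg_k(\mu)^2\ge\frac12\sg_k(\mu)^2,
\]
where we used \eqref{newton}. Together with \eqref{qprime}, this yields
\begin{equation}\label{two}
|\sg_k(\ka|1)|\le2\sqrt{a_1q},\qquad |\ka_i|a_i\le\sqrt{2a_iq}\quad(i\ge2),\qquad \sum_{i\ge2}|\ka_i|a_i\le\sqrt2\,\omega .
\end{equation}
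Now recall that $\sg_k(\ka|i)=\sg_k-\ka_ia_i$ and $\sum_i\ka_ia_i=k\sg_k$. Thus
\[
(k-1)\sg_k=\sum_{i\ge2}\ka_ia_i-\sg_k(\ka|1)\le4\omega .
\]
This proves the bound for $\sg_k$, and then \eqref{two} gives $|\sg_k(\ka|i)|\le6\omega$ for all $i$.

By \eqref{two}, we also have $\sg_k(\ka|i)\ge-2\sqrt{a_iq}$ for all $i$. If $\sg_k(\ka|i)<0$, then $\ka_i>0$, so that
\[
a_i=\sg_{k-1}-\ka_i\sg_{k-2}(\ka|i)\le\sg_{k-1}=\frac{\tr T_{k-1}}{d-k+1}\le\frac{\tr T_{k-1}}k .
\]
This proves the lower bound for $T_k$.

Finally, let $i<m$, so that $m\ge2$. By Lemma \ref{low}(ii) and \eqref{qprime},
\[
|\sg_k(\ka|im)|\le|\sg_k(\ka|i)|+|\ka_m|\,|\sg_{k-1}(\ka|im)|\le6\omega+\sqrt{k\,a_ia_m\ka_m^2}\le(6+\sqrt{2k})\,\omega .
\]
It remains to apply \eqref{Ndiag}.
\end{proof}

\subsection{An energy bound}
The following is a variant of the local estimates in \cite{TW}.

\begin{lem}\label{cacc}
Let $w\in C^3(B_2)$ be admissible and bounded. Then, with $C=C(d,k)$,
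\[
\int_{B_1}\sg_k\le C\big(\osc_{B_2}w\big)^k,\qquad
\cR:=\sum_{j=0}^{k-1}\int_{B_1}z^{k+1-j}\sg_j\le C\big(\osc_{B_2}w\big)^{k+1}.
\]
\end{lem}

\begin{proof}
By homogeneity, assume $-1\le w\le0$. Fix $\zeta\in C_c^\infty(B_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_1$, and put $s_j=\int_{B_2}\zeta^{2j}\sg_j$. For $1\le j\le k$, two integrations by parts give
\[
js_j=\int w\,\tr\big(T_{j-1}D^2(\zeta^{2j})\big)\le Cs_{j-1}.
\]
So $s_j\le C$ for all $j\le k$, which contains the first claim. For $0\le j\le k-1$, let
\[
I_j=\int\zeta^{2j}(\zeta z)^{k+1-j}\sg_j,\qquad J_j=\int\zeta^{2j}(\zeta z)^{k+1-j}T_j(\nu,\nu).
\]
Integrating the divergence of $\zeta^{k+1+j}z^{k+1-j}T_{j-1}\nabla w$ and using \eqref{div1}, we get $I_j\le J_j+CI_{j-1}$ for $j\ge1$. Since $I_0=J_0$, it follows that $\sum I_j\le C\sum J_j$.

Next, we integrate the divergence of $\zeta^{k+1+j}w\,z^{k-1-j}T_j\nabla w$. In \eqref{div1}, the term $(k-1-j)T_{j+1}(\nu,\nu)$ is nonnegative; it vanishes if $j=k-1$. Therefore
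\[
J_j\le k\int\zeta^{2j+2}(\zeta z)^{k-1-j}\sg_{j+1}+C\int\zeta^{2j}(\zeta z)^{k-j}\sg_j .
\]
By Young's inequality, $J_j\le\varepsilon\sum_{i\le k-1}I_i+C_\varepsilon(s_j+s_{j+1})$. Taking $\varepsilon$ small, we obtain $\sum I_j\le C$.
\end{proof}

\section{Interior estimates for stable solutions}\label{s3}

\subsection{Standing assumptions and three identities}
Until Subsection \ref{s35}, we assume that $w\in C^3(B_2)$ is a bounded admissible stable solution to \eqref{eq} in $B_2$, and that
\[
k\ge2,\qquad 2k\le d\le3k,\qquad 2<b<\min\{8,\,d-k+1\}.
\]
Fix a smooth radial function $\chi$, compactly supported in $B_1$, with $0\le\chi\le1$ and $\chi=1$ on $B_{1/2}$. For $0\le l\le k$, we write
\[
\langle h\rangle_l=\int h\;z^{l+1}\,r^{1-b-l}\,\chi^2\,dx
\]
and define
\begin{gather*}
X_l=\langle T_{k-l}(e,e)\rangle_l,\qquad Y_l=\langle T_{k-l}(e,\nu)\rangle_l,\qquad V_l=\langle T_{k-l}(\nu,\nu)\rangle_l,\\
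Z_l=\langle\tr T_{k-l}\rangle_l=(d-k+l)\langle\sg_{k-l}\rangle_l,\qquad Q=\int q\;r^{2-b}\chi^2\,dx .
\end{gather*}
Here $q$ is given by \eqref{q}. All these integrals are finite, because $b+k-1<d$. By the Cauchy--Schwarz inequality, the function $\omega$ of Lemma \ref{top} satisfies
\begin{equation}\label{omega}
\langle\omega\rangle_0\le\sqrt{QZ_1}.
\end{equation}
The letter $C_k$ denotes constants depending only on $k$, and $O(\cR)$ denotes a quantity bounded in absolute value by $C_k\cR$, with $\cR$ as in Lemma \ref{cacc}. Our goal is to prove that $Z_k\le C_k\cR$ for some $b>d-2k$.

\begin{lem}\label{ident}
For $0\le l\le k-1$,
\begin{align}
(k+1)X_l-(d-k+l)\,Y_{l+1}&=(l+1)\big\langle(e\cdot\nu)\,T_{k-l}(e,\nu)+N_{k-l}(\nu,e;\nu,e)\big\rangle_l,\label{Ia}\\
\frac{k+1}{d-k+l}\,Z_l&=(l+1)V_l+(b+l-1)Y_{l+1}+O(\cR).\label{Ib}
\end{align}
For $1\le l\le k$,
\begin{equation}\label{Ic}
Z_l=(b+l-1)X_l+(l+1)\big(Y_{l-1}-\langle(e\cdot\nu)\,\sg_{k-l+1}\rangle_{l-1}\big)+O(\cR).
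\end{equation}
\end{lem}

\begin{proof}
Each identity expresses that the divergence of a vector field has zero integral. The three fields below are locally Lipschitz away from the origin and are $O(r^{2-b-k})$ near it. Hence their flux through $\partial B_\varepsilon$ tends to zero as $\varepsilon\to0$.

For \eqref{Ib} we use $z^{l+1}r^{1-b-l}\chi^2\,T_{k-l-1}\nabla w$ and formula \eqref{div1}. For \eqref{Ic} we use $z^{l+1}r^{1-b-l}\chi^2\,T_{k-l}x$ and formula \eqref{div2}. In both cases, the term containing $\nabla\chi$ is supported in $B_1\setminus B_{1/2}$. It is bounded there by $C_kz^{k+1-j}\sg_j$, with $j=k-l-1$ and $j=k-l$ respectively.

For \eqref{Ia}, let $j=k-l-1$, and define a vector field $W$ by $W\cdot\xi=N_j(\xi,x;\nabla w,x)$. By antisymmetry, $W\cdot x=0$. Since $N_j$ is divergence free, \eqref{Nalg} gives
\begin{align*}
\dv W&=(k-l)\,r^2\,T_{k-l}(e,e)-(d-k+l)\,rz\,T_{k-l-1}(e,\nu),\\
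W\cdot\nabla z&=zr^2\big[T_{k-l}(e,e)-(e\cdot\nu)\,T_{k-l}(e,\nu)-N_{k-l}(\nu,e;\nu,e)\big].
\end{align*}
We now use the field $z^{l+1}r^{-1-b-l}\chi^2\,W$. The radial factors contribute nothing to its divergence, and we obtain \eqref{Ia}.
\end{proof}

\subsection{The stability inequality}
The next lemma is the only place in this section where the equation and stability are used.

\begin{lem}\label{SZ}
We have $Q\le\big(\frac b2-1\big)^2X_1+C_k\cR$.
\end{lem}

\begin{proof}
Write $T=T_{k-1}$, and let $\eta$ be Lipschitz with compact support. Differentiating \eqref{eq}, we get $\dv(T\nabla w_m)=-F'(-w)w_m$. We multiply by $w_m\eta^2$, sum over $m$ and integrate:
\[
\int F'(-w)z^2\eta^2=\int\tr(TA^2)\,\eta^2+2z\eta\,T(A\nu,\nabla\eta).
\]
By approximation, \eqref{stab} holds for $\varphi=z\eta$. Thus the left-hand side is at most
\[
\int T(A\nu,A\nu)\,\eta^2+2z\eta\,T(A\nu,\nabla\eta)+z^2\,T(\nabla\eta,\nabla\eta).
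\]
Hence $\int q\,\eta^2\le\int z^2T(\nabla\eta,\nabla\eta)$. It remains to take $\eta=\max\{r,\varepsilon\}^{1-b/2}\chi$ and let $\varepsilon\to0$.
\end{proof}

\subsection{Weighted estimate. Case $d=2k+2$}

\begin{pro}\label{small}
Let $k\ge2$ and $d=2k+2$. There is $b\in(2,2+\frac1k]$, depending only on $k$, such that $Z_k\le C_k\cR$.
\end{pro}

\begin{proof}
Let $2<b\le2+\frac1k$. By Lemma \ref{low}(i), $Z_1-bX_1\ge(1-\frac{bk}d)Z_1\ge\frac1dZ_1$. Identity \eqref{Ic} with $l=1$, Lemma \ref{top} and \eqref{omega} then give $Z_1\le C_k\sqrt{QZ_1}+C_k\cR$. Therefore $Z_1\le C_k(Q+\cR)$, with $C_k$ independent of $b$. By Lemma \ref{SZ},
\[
Z_1\le C_k(b-2)^2Z_1+C_k\cR .
\]
Fixing $b$ close to $2$, we get $Z_1\le C_k\cR$.

For $2\le l\le k$ we have $T_{k-l+1}\ge0$. Hence \eqref{Ic} and Lemma \ref{low}(i) imply
\begin{equation}\label{descent}
\Big(1-\frac{(b+l-1)\,k}{d\,l}\Big)Z_l\le C_k(Z_{l-1}+\cR).
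\end{equation}
The coefficient on the left is positive, since $b+l-1\le bl<dl/k$. The claim follows by induction on $l$.
\end{proof}

\subsection{Weighted estimate. Case $d=2k+7$}

\begin{pro}\label{large}
There is an absolute constant $k_0$ such that $Z_k\le C_k\cR$ whenever $k\ge k_0$, $d=2k+7$ and $b=\frac{15}2$.
\end{pro}

\begin{proof}
Fix $L=149$ and $t=\sqrt{19/20}$. These numbers are chosen so that
\begin{equation}\label{numbers}
t^2=\frac{L+1-b}{L+1},\qquad t^2(3t^2+b-2)=7.9325>7.5625=\Big(\frac b2-1\Big)^2 .
\end{equation}
Assume $k>L$, and set
\[
E=Q+Z_1+\dots+Z_L .
\]
In this proof, $C$ denotes absolute constants. For real numbers $P$ and $P'$, we write
\[
P\lesssim P'\qquad\text{if}\qquad P\le P'+Ck^{-1/2}E+C_k\cR,
\]
and $P\approx P'$ if both $P\lesssim P'$ and $P'\lesssim P$. Since $b$, $t$ and $L$ do not depend on $k$, the finitely many linear combinations of such relations taken below keep $C$ absolute. We will show that $E\lesssim0$.

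\smallskip
\textit{Step 1. Reduction to one sequence.}
For $0\le l\le L$, we have
\begin{equation}\label{apriori}
|X_l|+|Y_l|+|V_l|+Z_l\le CE,\qquad \big\langle|N_{k-l}(\nu,e;\nu,e)|\big\rangle_l\le C\sqrt k\,E .
\end{equation}
For $l\ge1$ this follows from Lemma \ref{low}, and for $l=0$ from Lemma \ref{top} and \eqref{omega}. Define
\[
m_0=V_0,\qquad m_{l+1}=Y_l\quad(0\le l\le L+1).
\]
We claim that
\begin{equation}\label{moments}
X_l\approx m_{l+2},\qquad V_l\approx m_l,\qquad Z_l\approx(l+1)\,m_l+(b+l-1)\,m_{l+2}\qquad(0\le l\le L).
\end{equation}
Indeed, divide \eqref{Ia} by $d-k+l=k+7+l$. By \eqref{apriori}, we obtain the first relation. Next, \eqref{Ib} gives
\[
Z_l\approx(l+1)V_l+(b+l-1)m_{l+2}\qquad(0\le l\le L),
\]
which proves the claim for $l=0$. For $1\le l\le L$, we have $\langle\sg_{k-l+1}\rangle_{l-1}\le Z_{l-1}/k\le CE/k$. So \eqref{Ic} gives
\[
Z_l\approx(b+l-1)m_{l+2}+(l+1)m_l .
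\]
Comparing the last two formulas, we find $V_l\approx m_l$, and \eqref{moments} is proved.

\smallskip
\textit{Step 2. The sequence is almost nonincreasing.}
We have
\[
V_l-2tY_l+t^2X_l=\langle T_{k-l}(\nu-te,\nu-te)\rangle_l .
\]
For $l\ge1$ this is nonnegative. For $l=0$ it is at least $-Ck^{-1/2}E$, by the lower bound for $T_k$ in Lemma \ref{top}. Put $D_l=m_l-t\,m_{l+1}$. By \eqref{moments},
\begin{equation}\label{convex}
D_l-tD_{l+1}=m_l-2t\,m_{l+1}+t^2m_{l+2}\gtrsim0\qquad(0\le l\le L).
\end{equation}
Since $d\ge2k$, Lemma \ref{low}(i) gives $Z_L\ge2LX_L$. By \eqref{moments}, this reads $(L+1)m_L\gtrsim(L+1-b)m_{L+2}$. In view of \eqref{numbers}, we conclude that
\begin{equation}\label{end}
D_L+tD_{L+1}=m_L-t^2m_{L+2}\gtrsim0 .
\end{equation}
Adding \eqref{end} to \eqref{convex} with $l=L$, we get $D_L\gtrsim0$. Downward induction in \eqref{convex} then yields
\begin{equation}\label{mono}
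m_l\gtrsim t\,m_{l+1}\qquad(0\le l\le L).
\end{equation}

\smallskip
\textit{Step 3. A lower bound for $Q$.}
Let $\Pi=I-\nu\otimes\nu$ and $T=T_{k-1}$, so that $q=\tr(\Pi ATA)$. For every real $y$, we have $\tr\big(\Pi(A-yI)T(A-yI)\big)\ge0$. By \eqref{Talg}, this means that
\[
q\ge2y\big[(k-1)\sg_k+T_k(\nu,\nu)\big]-y^2\big[\tr T-T(\nu,\nu)\big].
\]
We choose $y=tz/r$, multiply by $r^{2-b}\chi^2$ and integrate. Since $(k-1)\langle\sg_k\rangle_0\approx Z_0$, relations \eqref{moments} and \eqref{mono} give
\begin{equation}\label{lower}
\begin{aligned}
Q&\gtrsim2t\,(Z_0+V_0)-t^2(Z_1-V_1)\\
&\approx2t\big(2m_0+(b-1)m_2\big)-t^2(m_1+b\,m_3)\\
&\gtrsim t^2\big(3m_1+(b-2)m_3\big).
\end{aligned}
\end{equation}

\smallskip
\textit{Step 4. Absorption.}
By \eqref{mono}, $m_1\gtrsim t^2m_3$. Combining this with \eqref{lower} and Lemma \ref{SZ}, we obtain
\[
t^2(3t^2+b-2)\,m_3\lesssim Q\lesssim\Big(\frac b2-1\Big)^2m_3 .
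\]
By the strict inequality in \eqref{numbers}, $m_3\lesssim0$, and hence $Q\lesssim0$. Since $m_3\approx X_1\ge0$, inequality \eqref{lower} shows that $m_1\lesssim0$. Then \eqref{mono} and \eqref{end} give $m_l\lesssim0$ for $1\le l\le L+2$, and \eqref{moments} gives $Z_l\lesssim0$ for $1\le l\le L$. Thus
\[
E\le Ck^{-1/2}E+C_k\cR .
\]
We fix $k_0>L$ with $Ck_0^{-1/2}\le\frac12$. As $E$ is finite, $E\le C_k\cR$ for $k\ge k_0$.

Finally, \eqref{descent} holds in the present case as well. For $l>L$ its coefficient is positive, because $b+l-1<2l<dl/k$. Starting from $Z_L\le C_k\cR$, we obtain $Z_k\le C_k\cR$ by induction.
\end{proof}

\subsection{Proofs of Theorem \ref{main} and Corollary \ref{liouville}}\label{s35}

\begin{proof}[Proof of Theorem \ref{main}]
As in \cite{CFRS}, we first add superfluous variables. This replaces $A$ by $A\oplus0$ and $T_{k-1}$ by $T_{k-1}\oplus\sg_{k-1}I$. Admissibility and the equation are preserved, and so is stability, by Fubini's theorem. We may therefore assume that either $k\ge k_0$ and $d=2k+7$, or $d=2k+2$. Let $b$ be as in Proposition \ref{large} or Proposition \ref{small}, respectively, and put
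\[
\alpha=\frac{b-(d-2k)}{k+1}>0 .
\]
In the first case $\alpha=\frac1{2k+2}$.

Recall that $Z_k=d\int z^{k+1}r^{1-b-k}\chi^2$. For a bounded stable solution in $B_2$ and $\rho\le\frac12$, the two propositions and Lemma \ref{cacc} give
\[
\int_{B_\rho}|\nabla w|^{k+1}\le C_k\,\rho^{\,b+k-1}\big(\osc_{B_2}w\big)^{k+1},\qquad\text{and so}\qquad
\int_{B_\rho}|\nabla w|\le C_k\,\rho^{\,d-1+\alpha}\osc_{B_2}w .
\]
The function $x\mapsto w(y+Rx)$ is a stable solution for the nonlinearity $R^{2k}F$, so the last estimate can be translated and rescaled. By Morrey's lemma \cite[Theorem 7.19]{GT}, for every ball $B_R(y)$ in which $w$ is a bounded stable solution,
\begin{equation}\label{decay}
\osc_{B_\rho(y)}w\le C_k\Big(\frac\rho R\Big)^\alpha\osc_{B_R(y)}w\qquad(0<\rho\le R).
\end{equation}

It remains to bound $\sup_{B_{3/4}}|w|$ by $\|w\|_{L^1(B_1)}$. Let $y$ maximize $(\frac78-|y|)^d|w(y)|$ over $\overline B_{7/8}$. We may assume that the maximum is positive, and we set $\delta=\frac78-|y|$. Then $|w|\le2^d|w(y)|$ on $B_{\delta/2}(y)$. By \eqref{decay}, $|w|\ge\frac12|w(y)|$ on $B_{\theta\delta}(y)$ for some $\theta=\theta(k)\in(0,\frac12)$. Hence $\delta^d|w(y)|\le C_k\|w\|_{L^1(B_1)}$, which is the required bound. Together with \eqref{decay}, it proves the theorem.
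\end{proof}

\begin{proof}[Proof of Corollary \ref{liouville}]
After subtracting a constant from $w$ and translating $F$, we may assume $w\le0$. Since $w$ is subharmonic, the mean of $|w|$ over $B_R$ is at most $|w(0)|$. Theorem \ref{main}, applied to $w(R\,\cdot)$, gives $|w(x)-w(0)|\le C(|x|/R)^\alpha|w(0)|$ for $|x|\le R/2$. Now let $R\to\infty$.
\end{proof}

\section{The extremal solution}\label{s4}

In this section, $\Om$ and $F$ are as in Theorem \ref{extremal}, and $F$ is extended to a smooth positive function on $\R$. We use the following classical facts on the Dirichlet problem
\[
S_k(D^2w)=\psi(x,w)\ \text{ in }\Om,\qquad w=0\ \text{ on }\partial\Om,
\]
where $\psi>0$ is of class $C^{2,1/2}$; see \cite{CNS,CW} and \cite[Section 3]{W}.
\begin{itemize}
\item[(E1)] If $\psi=\psi(x)$, there is a unique admissible solution in $C^{4,1/2}(\overline\Om)$.
\item[(E2)] An admissible solution $w\in C^{4}(\overline\Om)$ with $|w|\le M$ satisfies $\|w\|_{C^3(\overline\Om)}\le C$. Here $C$ depends only on $\Om$, $k$, $M$, and on the minimum and the $C^2$ norm of $\psi$ on $\overline\Om\times[-M,M]$.
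\end{itemize}
If $\psi$ is smooth, so are the solutions, by Schauder theory. Also, if two functions $v,v'\in C^2(\overline\Om)$ have Hessians in $\Gamma_k$, then $S_k(D^2v)-S_k(D^2v')=a^{ij}(v-v')_{ij}$ with $(a^{ij})$ uniformly elliptic, by the convexity of $\Gamma_k$.

\subsection{Minimal solutions}
A \emph{subsolution} to \eqref{P} is an admissible $\underline w\in C^\infty(\overline\Om)$ with $S_k(D^2\underline w)\ge\la F(-\underline w)$ and $\underline w=0$ on $\partial\Om$. The following lemma uses standard arguments and holds in every dimension.

\begin{lem}\label{minimal}
If \eqref{P} has a subsolution, then it has a minimal solution $w_\la\in C^\infty(\overline\Om)$. This solution lies above every subsolution, and it is stable.
\end{lem}

\begin{proof}
\textit{Step 1. There is a solution above any two subsolutions $\underline w_1,\underline w_2$.}
Let $\mathcal X$ be the space of $C^{2,1/2}(\overline\Om)$ functions vanishing on $\partial\Om$. For $v\in\mathcal X$, let $Kv\in\mathcal X$ be the admissible solution to $S_k(D^2Kv)=\la F(-v)$. By (E1), (E2) and the comparison principle, $K$ is continuous and compact. Let $U$ be the set of $v\in\mathcal X$ with $\|v\|_{\mathcal X}<R$ such that, for $i=1,2$, the function $v-\underline w_i$ is positive in $\Om$ and has negative outer normal derivative on $\partial\Om$. This set is open, and $0\in U$ by Hopf's lemma.

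Suppose that $v=sKv\in\overline U$ with $0<s<1$. Then $\underline w_i\le v\le0$, and therefore
\[
S_k(D^2v)<S_k(D^2Kv)=\la F(-v)\le S_k(D^2\underline w_i).
\]
By comparison, $\underline w_i\le Kv\le0$. Applying (E2) to the equation $S_k(D^2Kv)=\la F(-sKv)$, we get $\|v\|_{\mathcal X}<R$ if $R$ is large, independently of $s$. The strong maximum principle and Hopf's lemma now give $v\in U$. So $v\ne sKv$ on $\partial U$ for $0<s<1$. By the Leray--Schauder principle, $K$ has a fixed point in $\overline U$.

\textit{Step 2. Minimality.}
By (E2), the solutions lying above a fixed subsolution form a compact set in $C^2(\overline\Om)$. Let $w_\la$ maximize $\int_\Om w$ on this set. Step 1, applied to $w_\la$ and any subsolution, shows that $w_\la$ lies above that subsolution.

\textit{Step 3. Stability.}
Let $\mathcal L\varphi=S_k^{ij}(D^2w_\la)\varphi_{ij}+\la F'(-w_\la)\varphi$. If $w_\la$ is not stable, the first Dirichlet eigenfunction $\varphi_1>0$ satisfies $\mathcal L\varphi_1=\mu\varphi_1$ with $\mu>0$. Let $\varphi_0$ solve $S_k^{ij}(D^2w_\la)(\varphi_0)_{ij}=1$ with zero boundary values. For small $\varepsilon>0$, the function $\varphi=\varphi_1+\varepsilon\varphi_0$ is positive in $\Om$, and $\mathcal L\varphi>0$ on $\overline\Om$. Then $w_\la+s\varphi$ is a subsolution for small $s>0$, which contradicts Step 2.
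\end{proof}

\subsection{Proof of Theorem \ref{extremal}}
The solution to $S_k(D^2v)=1$ with zero boundary values is a subsolution for small $\la$, so $\la^\#>0$. A solution for some parameter is a subsolution for all smaller ones. By Lemma \ref{minimal}, $w_\la$ exists for $0<\la<\la^\#$, is stable, and decreases as $\la$ increases.

As in \cite{FLN,C10}, we use moving planes to keep the minimum of $w_\la$ away from the boundary. By uniform convexity, there is $\delta=\delta(\Om)>0$ such that every cap of $\Om$ of height at most $\delta$ is reflected into $\Om$. The difference of $w_\la$ and its reflection solves a linear uniformly elliptic equation with bounded coefficients. Hence the argument of \cite{BN} applies and shows that $w_\la$ is nonincreasing along each inner normal segment of length $\delta$. Thus, for small $\delta$, the value $M=\|w_\la\|_{L^\infty(\Om)}$ is attained by $|w_\la|$ at a point $y$ with $B_\delta(y)\subset\Om$.

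By \eqref{decay}, there is $\theta=\theta(k)\in(0,\frac12)$ such that $|w_\la|\ge M/2$ on $B_{\theta\delta}(y)$. The first estimate of Lemma \ref{cacc}, rescaled, then gives
\[
\la\,F(M/2)\,|B_{\theta\delta}|\le\int_{B_{\delta/2}(y)}S_k(D^2w_\la)\le C(\Om,k)\,M^k .
\]
The function $M^k/F(M/2)$ is bounded and tends to $0$ as $M\to\infty$. Hence $\la^\#<\infty$, and $M$ stays bounded as $\la\uparrow\la^\#$. By (E2) and monotonicity, $w_\la$ converges in $C^2(\overline\Om)$ to a smooth stable solution at $\la^\#$. Any solution at $\la^\#$ lies below every $w_\la$ with $\la<\la^\#$, so the limit is the minimal solution. \qed

\begin{rem}[Optimality]\label{sharp}
Let $d\ge2k+8$, $\Om=B_1$ and $F(s)=e^s$. The function $w^*=2k\ln|x|$ is a singular solution to \eqref{P} with $\la^*=\frac1d\binom dk(2k)^k(d-2k)$. By \cite[Theorem 3.1]{JS}, there is exactly one regular radial solution for each $\la<\la^*$, its sup norm tends to infinity as $\la\uparrow\la^*$, and there is none for $\la\ge\la^*$. These are the stable solutions $w_\la$ of Lemma \ref{minimal}, since minimal solutions are unique and hence radial. They decrease to $w^*$ by \cite[Theorem 1.7]{OSS}, so they are bounded in $L^1(B_1)$ but not in $L^\infty(B_{1/2})$. Therefore Theorems \ref{main} and \ref{extremal} both fail for $d\ge2k+8$.
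\end{rem}

\subsection*{Open problems}
Three questions are left open by this work.
\begin{itemize}
\item[(i)] Does Theorem \ref{main} hold for $d\le2k+7$ and every $k\ge2$? For small $k$, the right-hand side of \eqref{Ia} and the negative part of $T_k$ can no longer be treated as errors.
\item[(ii)] Does Theorem \ref{extremal} hold in uniformly $(k-1)$-convex domains, where moving planes are not available?
\item[(iii)] For $d\ge2k+8$, do the sharp growth rates of \cite{NS1,NS2} have nonradial analogues in Morrey spaces?
\end{itemize}

\end{document}
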